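# Connection formulae for isomonodromic tau functions with irregular singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the large time behaviour, constant factor included, of the Jimbo–Miwa–Ueno tau function of a linear system of any size and with any number of poles, at least one of them irregular. In every direction carrying a smooth, simply branched Boutroux curve, the generic tau function is asymptotic to a constant times an explicit theta-functional expression. When the curve passes through a nodal degeneration, the constant is multiplied by a product of Barnes $G$-functions, which we compute together with its numerical factor. For $2\times2$ systems this solves the constant problem between all directions outside a set of real codimension two. No special solutions are used.

## 1. Introduction and statement of results

### 1.1. Linear systems

Let $A(z)$ be a traceless rational $N\times N$ matrix, and consider
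$$\partial_z\Phi=A(z)\Phi. \tag{1.1}$$
A pole $a$ of Poincaré rank $r_a$ is irregular if $r_a>0$ and Fuchsian otherwise. We assume that $\infty$ is irregular, and put $x_a=z-a$, $x_\infty=1/z$. As in [JMU], we assume formal solutions of the form
$$G_a(z)e^{\Theta_a(z)},\qquad \Theta_a=Q_a+\theta_a\ln x_a .$$
Here $G_a$ is an invertible power series in $x_a$, and $Q_a,\theta_a$ are diagonal and traceless. The matrix $Q_a$ is a polynomial of degree $r_a$ in $1/x_a$ without constant term. At an irregular pole its leading coefficient has distinct entries. At a Fuchsian pole the entries of $\theta_a$ are distinct modulo $\mathbb Z$.

The *times* are $t=(a,Q_a)$, and $\mathcal T$ is the universal cover of the space of times. The *monodromy data* consist of the exponents $\theta_a$, the Stokes matrices and the connection matrices. The exponents are fixed unless we say otherwise. Each $G_a$ is defined up to a constant diagonal right factor, whose choice we call a *framing*. Modulo conjugation and framing, the monodromy data depend on $2g$ parameters, where
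$$g=\tfrac12N(N-1)\sum_a(r_a+1)-N^2+1 .$$
We assume $g\ge1$. The cases $N=2$, $g=1$ give Painlevé II, III($D_6$), IV and V.

### 1.2. Tau function

The tau function is defined up to a constant factor by
$$d_t\ln\tau=\omega_{\rm JMU}=-\sum_a\operatorname{res}_a\operatorname{Tr}\big(G_a^{-1}G_a'\,d_t\Theta_a\big).$$
Its, Lisovyy and Prokhorov [ILP] introduced the form
$$\omega=\sum_a\operatorname{res}_a\operatorname{Tr}\big(A\,dG_a\,G_a^{-1}\big), \tag{1.2}$$
where $d$ acts on the times and on the framed monodromy data. We use three known properties of it.

1. Along the time directions $\omega=\omega_{\rm JMU}$. The form $d\omega$ is a time-independent 2-form on the monodromy data [ILP, Lemma 4.1, Theorem 4.2].
2. Locally, $\omega$ is the sum of a holomorphic form and the logarithmic differential of a holomorphic function. This is the theorem of Malgrange and Miwa [Mal, Miw], with the monodromy directions included as in [Ber1]; see [ILP, Remark 4.4].
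3. The form $\omega$ is invariant under constant gauge transformations. A change of framing $G_a\mapsto G_ad_a$ adds $\operatorname{Tr}(\theta_a\,d\ln d_a)$ to it.

### 1.3. Connection problem

For $s>0$, let $st$ be obtained from $t$ by multiplying all $Q_a$ by $s$. The limit $s\to+\infty$ is the large time regime. In each direction $t$ one expects $\tau(st)$ to behave like a constant $\mathcal C$ times an explicit function. The ratio of the constants for two directions depends only on the monodromy data. Its evaluation is the *constant problem* of [ILP].

So far this problem has been treated one equation at a time. One starts from known asymptotics of a Painlevé transcendent, integrates (1.2), and fixes the remaining numerical factor by a special solution or a symmetry. Neither input is available for a general system (1.1). We derive the asymptotics directly from the spectral curve. To find the numerical factor, we go *around* each wall in the space of spectral curves, letting a monodromy coordinate become exponentially small.

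### 1.4. Summary of results

Let $K$ be the canonical bundle of $\mathbb P^1$ and $D=\sum_a(r_a+1)a$. A *spectral curve* over $t$ is a curve
$$\Sigma:\quad\lambda^N+H_2\lambda^{N-2}+\dots+H_N=0,\qquad H_k\in H^0\big(K(D)^k\big),$$
in the total space of $K(D)$, subject to two conditions. At an irregular pole, the roots $\lambda$ differ from the entries of $dQ_a$ by holomorphic forms. At a Fuchsian pole, $H_k$ has a pole of order less than $k$. These curves form an affine bundle over $\mathcal T$ with $g$-dimensional fibres.

Let $\pi:\Sigma\to\mathbb P^1$ be the projection and $z^1,\dots,z^N$ the points over $z$. Let $\mathcal P$ be the set of points over the irregular poles. Each $p\in\mathcal P$ corresponds to a diagonal entry $\Theta_p=Q_p+\theta_p\ln x_a$.

- $\Sigma$ is *regular* if it is smooth and every fibre, except those over Fuchsian poles, contains at most one ramification point, which is simple. It then has genus $g$ and is totally ramified over the Fuchsian poles.
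- $\Sigma$ is *nodal* if the same holds, except that some fibres contain one ordinary node and no ramification of the normalization. A node can lie over a Fuchsian pole only if $N=2$.
- $\Sigma$ is *Boutroux* if $\operatorname{Re}\lambda=du$ for a continuous function $u$ on $\Sigma\setminus\mathcal P$.

At fixed $t$, the variations of $\lambda$ on a regular curve are the holomorphic differentials. Regular Boutroux curves therefore persist under small changes of $t$.

Let $\Sigma$ be regular. A *marking* is a canonical dissection by cycles $\mathsf a_k,\mathsf b_k$ through a point $o$, together with cuts $l_p$ from $o$ to the points of $\mathcal P$. Let $\mathbb B$ be the period matrix, $\vartheta$ the Riemann theta function and $B$ the normalized Bergman bidifferential. For $\alpha,\beta\in\mathbb C^g$, let $\Omega$ be the differential with singular parts $d\Theta_p$, no other poles, and $\oint_{\mathsf a}\Omega=\alpha$. Put
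$$U=\frac1{2\pi i}\Big(\oint_{\mathsf b}\Omega-\beta\Big),\qquad 
\mathcal F=\frac12\sum_{p}\big(\theta_p\mu_p-\operatorname{res}_pQ_p\Omega\big)+\frac1{4\pi i}\,\alpha\cdot\oint_{\mathsf b}\Omega,$$
where $\mu_p=\lim_{q\to p}\big(\int_o^q\Omega-\Theta_p(q)\big)$.

To each branch point $b$ attach the numbers
$$(m,\ell,\kappa_b)=\begin{cases}\big(2,\,3,\,-\tfrac1{24}\big)&\text{if $b$ is not a pole},\\[2pt] \big(N,\,1,\,\tfrac N2\operatorname{Tr}\theta_b^2-\tfrac{N^2-1}{24}\big)&\text{if $b$ is a Fuchsian pole}.\end{cases}$$
Let $c_b\neq0$ be the coefficient of $(z-b)^{\ell/m}$ in $\int\lambda$ at the ramification point. Define
$$\mathcal N(t,\Sigma;\alpha)=e^{\mathcal F}\,\tau_B^{-1/2}\prod_bc_b^{\kappa_b},\qquad 
d\ln\tau_B^{-1/2}=-\sum_bdb\,\operatorname{res}_{z=b}\sum_{j<k}\frac{B(z^j,z^k)}{dz}. \tag{1.3}$$
Here $\tau_B$ is the Bergman tau function [Kor]. Its constant factor is fixed at one marked curve, and $\mathcal N$ is then continued along paths of regular curves.

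**Theorem A.** *Let $\Sigma$ be a marked regular Boutroux curve over $t$. There are monodromy data $M(\alpha,\beta)$, given by Laurent polynomials in $e^{\alpha_k},e^{\beta_k}$, such that every tau function with these data satisfies*
$$\tau(st)=\mathcal C\,\mathcal N(st,s\Sigma;\alpha)\Big[\vartheta(U)+O\big(s^{-\varepsilon}e^{\pi\operatorname{Im}U\cdot(\operatorname{Im}\mathbb B)^{-1}\operatorname{Im}U}\big)\Big],\qquad s\to+\infty. \tag{1.4}$$
*Here $\varepsilon>0$, $\mathcal C\ne0$, and $U$ is computed for the times $st$. The estimate is locally uniform, with the same $\alpha,\beta,\mathcal C$, as $(t,\Sigma)$ moves through regular Boutroux curves. When the exponents also vary, the points $M(\alpha,\beta)$ cover a Zariski open dense set of monodromy data, up to conjugation and framing.*

Now let $\Sigma_0$ be a nodal Boutroux curve over $t_0$, and let $\Sigma_\pm$ be regular Boutroux curves sufficiently close to it. Each node $e$ has a vanishing cycle $\gamma_e$ with period $Z_e=\oint_{\gamma_e}\lambda$. Orient $\gamma_e$ so that $\operatorname{Im}Z_e>0$ on $\Sigma_+$. Let $F$ be the set of nodes with $\operatorname{Im}Z_e<0$ on $\Sigma_-$.

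Continue the marking and $\mathcal N$ from $\Sigma_+$ to $\Sigma_-$ through regular curves near $\Sigma_0$. The path is chosen so that the $Z_e$ with $e\in F$ cross the negative real axis and the others stay in the closed upper half-plane.

Write $\gamma_e=m_e\cdot\mathsf a+n_e\cdot\mathsf b$ in $H_1(\Sigma_+)$, and let $\circ$ be the intersection index. Given $(\alpha^+,\beta^+)$, put
$$\nu_e=\frac{m_e\cdot\alpha^++n_e\cdot\beta^+}{2\pi i}+\frac{m_e\cdot n_e}2+\sum_p(\gamma_e\circ l_p)\,\theta_p .$$
Let $I_e=\{\nu_e\}$, unless $e$ lies over a Fuchsian pole with exponents $\pm\theta$, in which case $I_e=\{\nu_e+\theta,\nu_e-\theta\}$. Finally, put
$$L_e=\sum_{\nu\in I_e}\ln\big(1-e^{2\pi i\nu}\big),\qquad \mathsf E(\nu)=(2\pi)^\nu e^{\frac{i\pi\nu^2}2-\frac{i\pi}{12}}\,\frac{G(1-\nu)}{G(1+\nu)},$$
where $G$ is the Barnes function.

**Theorem B.** *Suppose that no $\nu\in I_e$, $e\in F$, is an integer. A tau function with parameters $\alpha^+,\beta^+,\mathcal C_+$ on $\Sigma_+$ has on $\Sigma_-$ the parameters*
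$$\alpha^-=\alpha^+-\sum_{e\in F}n_eL_e,\qquad\beta^-=\beta^++\sum_{e\in F}m_eL_e, \tag{1.5}$$
$$\frac{\mathcal C_+}{\mathcal C_-}=\exp\bigg[\frac{(\alpha^--\alpha^+)\cdot(\beta^++\beta^-)}{4\pi i}-\frac12\sum_{e\in F}(m_e\cdot n_e)L_e\bigg]\prod_{e\in F}\prod_{\nu\in I_e}\mathsf E(\nu). \tag{1.6}$$

The same constant governs the direction $t_0$ itself. For the Painlevé equations these directions are the canonical rays. Choose the marking so that all $n_e=0$, and write $\alpha,\beta$ for $\alpha^+,\beta^+$. Let $\alpha_0$ be the value of $\oint_{\mathsf a}\lambda$ on $\Sigma_0$. For $\alpha/s$ near $\alpha_0$, let $\Sigma_\alpha$ be the curve over $t_0$ near $\Sigma_0$ with $\oint_{\mathsf a}\lambda=\alpha/s$. With $y_e=m_e\cdot\alpha/2\pi i$, put
$$\mathcal N_0(\alpha)=\mathcal N(st_0,s\Sigma_\alpha;\alpha)\prod_e\prod_{\nu\in I_e}y_e^{\frac1{12}-\frac{\nu^2}2}\,e^{\nu y_e-\frac{y_e^2}4}\;\frac{G(1+\nu)}{(2\pi)^{\nu/2}\,e^{\zeta'(-1)}}. \tag{1.7}$$
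Here $\ln y_e$ is real when $Z_e\in i\mathbb R_{>0}$ on the side of $\Sigma_+$. The singularities at $y_e=0$ are removable.

**Theorem C.** *Suppose that no $\nu\in\bigcup_eI_e$ is an integer, and that no two of these numbers with the same vector $m_e$ differ by a nonzero integer. Then, for small $\delta>0$,*
$$\tau(st_0)=\mathcal C_+\sum_{n}e^{-n\cdot\beta}\,\mathcal N_0(\alpha+2\pi in)\big(1+O(s^{-\varepsilon})\big). \tag{1.8}$$
*The sum is over $n\in\mathbb Z^g$ with $|\alpha+2\pi in-s\alpha_0|<\delta s$, and the errors are uniform in $n$.*

The last theorem shows where these results apply.

**Theorem D.** *(a) Let $N=2$. Over every $t$ there is exactly one Boutroux curve. It is regular for an open dense set of $t$, and nodal outside a set of real codimension two. For generic monodromy, the connection constant between any two regular directions is a finite product of factors (1.6).*

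*(b) Let $N$ be arbitrary and let $\infty$ be the only pole. Then regular Boutroux curves exist, and they accumulate at a nodal Boutroux curve with $N$ rational components.*

### 1.5. Outline of the paper

Section 2 computes $\omega$ for an abelian Riemann–Hilbert problem on $\Sigma$. Section 3 turns abelian monodromy into monodromy data for (1.1). Section 4 compares the two problems and proves Theorem A. Theorems B and C are proved in Section 5 and Theorem D in Section 6, which ends with a check against Painlevé II.

### 1.6. Remarks

For $N\ge3$ we do not prove that a generic direction carries a regular Boutroux curve, or that any two such directions can be joined through nodal curves. The solution of the constant problem is therefore complete only for $N=2$. Ramified irregular poles, such as that of Painlevé I, are not considered.

Connection constants for generic solutions were obtained for Painlevé III($D_8$) in [IP], for Painlevé VI and homogeneous Painlevé II in [ILP], for Painlevé I in [LR], and for inhomogeneous Painlevé II in [ILTZ]. Formulae for Painlevé V were conjectured in [LNR]. The function $\mathsf E$ appears, up to a constant, in [LR]. Dilogarithms as changes of normalization of Fuchsian tau functions are studied in [BK].

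The shape of our answer was anticipated in the physics literature. The right side of (1.4) is the leading term of the partition function of [EM]. Jumps of the type (1.6) were proposed for $2\times2$ systems in [CLT], and were derived for Painlevé I from exact WKB conjectures in [Iw, IM]; see also [IT]. Fourier expansions on canonical rays are discussed in [ILP, BLMST, IILZ].

We borrow several ideas: nonabelianization by spectral networks [GMN], studied for exact Lagrangians in [CN]; the flip (1.5), which goes back to [DDP, IN]; matching on two circles [KM]; and finding Boutroux curves by minimizing an area [EO]. Existence and uniqueness results close to the first sentence of Theorem D(a) are in [Ber2, GW].

## 2. Abelian problem

Let $\Sigma$ be regular and marked. Let $v$ be the vector of normalized holomorphic differentials and $E$ the prime form. If $\vartheta(U)\neq0$, put, following [Kor],
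$$\psi(p,q)=\frac{\vartheta\big(U+\int_p^qv\big)}{\vartheta(U)E(p,q)}\,e^{\int_p^q\Omega},\qquad \mathcal K(z_0,z)_{jk}=\frac{(z-z_0)\,\psi(z_0^j,z^k)}{\sqrt{dz_0}\sqrt{dz}} .$$
The product $\mathcal K(z_0,z)\mathcal K(z,z_1)$ is single-valued and holomorphic in $z\in\mathbb P^1$, so it equals $\mathcal K(z_0,z_1)$. Hence, for a fixed generic $z_0$, the matrix $\Psi(z)=\mathcal K(z_0,z)$ is invertible.

The columns of $\Psi$ are branches of one multivalued vector function on $\Sigma$. They span a rank one local system $\mathbb L$ on the complement of $\mathcal P$ and the ramification points. Its monodromies along $\mathsf a_k,\mathsf b_k$ are $\pm e^{\alpha_k},\pm e^{\beta_k}$. All framings are fixed by taking the branch on the cut surface.

Near an irregular pole, $\Psi=G_ae^{\Theta_a}$. Near a branch point, expansion in powers of $(z-b)^{1/m}$ gives $\Psi=G_b(z)(z-b)^\Delta\cdot\mathrm{const}$ with $G_b$ holomorphic and invertible. On the $m$ ramified sheets
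$$\Delta=\operatorname{diag}\Big(\frac{2k-m-1}{2m}\Big)_{k=1}^m,\qquad\operatorname{Tr}\Delta^2=\frac{m^2-1}{12m},$$
and $\Delta$ vanishes on the others. Thus $\Psi$ solves a rational system with Fuchsian poles at the branch points. Write $\omega[\Psi]$ for its form (1.2).

**Proposition 2.1.** *As $t$, the branch points, $\alpha$ and $\beta$ vary,*
$$\omega[\Psi]+\frac{\alpha\cdot d\beta}{2\pi i}=d\ln\big(e^{\mathcal F}\tau_B^{-1/2}\vartheta(U)\big). \tag{2.1}$$

*Proof.* The bilinear relations and Rauch's formulae [Fay, Kri, Kor] give, for any variation $\delta$,
$$\begin{aligned}
\delta\mathcal F&=-\sum_p\operatorname{res}_p\delta\Theta_p\,(\Omega-d\Theta_p)+\frac{\delta\alpha}{2\pi i}\cdot\oint_{\mathsf b}\Omega+\frac12\sum_b\delta b\operatorname{res}_b\frac{\Omega^2}{dz},\\
\delta U&=-\sum_p\operatorname{res}_p\delta\Theta_p\,v+\frac{\mathbb B\,\delta\alpha-\delta\beta}{2\pi i}+\sum_b\delta b\operatorname{res}_b\frac{\Omega v}{dz},\\
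\delta\mathbb B&=2\pi i\sum_b\delta b\operatorname{res}_b\frac{vv^T}{dz}.
\end{aligned} \tag{2.2}$$
Expanding $\mathcal K$ on the diagonal shows that $\Psi^{-1}\Psi'dz$ has off-diagonal entries $\psi(z^j,z^k)$. Its diagonal entries are the values of $\mathcal J=\Omega+\nabla\ln\vartheta(U)\cdot v$.

For a variation of the irregular times, property 1 gives $\omega[\Psi]=-\sum_p\operatorname{res}_p\delta\Theta_p(\mathcal J-d\Theta_p)$. This agrees with (2.1) by (2.2).

For $\partial_b$ it gives $\frac12\operatorname{res}_b\operatorname{Tr}(\Psi^{-1}\Psi')^2$. Fay's identity reads
$$\psi(p,q)\psi(q,p)=-B(p,q)-v(p)^T\nabla^2\ln\vartheta\,v(q).$$
Together with $\sum_jv(z^j)=0$, it yields
$$\tfrac12\operatorname{Tr}(\Psi^{-1}\Psi')^2dz^2=\tfrac12\sum_j\Big(\Omega^2+2\Omega\,\frac{\nabla\vartheta\cdot v}{\vartheta}+\frac{v^T\nabla^2\vartheta\,v}{\vartheta}\Big)(z^j)-\sum_{j<k}B(z^j,z^k).$$
This agrees with (2.1) by (2.2), (1.3) and the heat equation for $\vartheta$.

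Finally let $\delta$ change only $\alpha,\beta$. The diagonal entries of $\Psi^{-1}\Psi'\Psi^{-1}\delta\Psi\,dz$ define a differential on the cut surface, whose residues add up to $\omega[\Psi]$. Its jumps across $\mathsf a_k$ and $\mathsf b_k$ are $\mathcal J\delta\beta_k$ and $\mathcal J\delta\alpha_k$. Integration along the boundary gives
$$2\pi i\,\omega[\Psi]=\delta\alpha\cdot\oint_{\mathsf b}\mathcal J-\delta\beta\cdot\oint_{\mathsf a}\mathcal J .$$
By (2.2), this is again (2.1). $\square$

## 3. Monodromy data

### 3.1. Local models

Let $\xi_1,\dots,\xi_m$ be the $m$-th roots of $\zeta$ and $\Xi=\operatorname{diag}(\xi_j)$. Put $Y_0(\zeta)=\big(\xi_j^{k-(m+1)/2}\big)_{k,j}$, which equals $\zeta^\Delta$ times a constant matrix. The matrix $C(\zeta)=Y_0\Xi Y_0^{-1}$ has ones above the diagonal, $\zeta$ in the lower left corner, and zeros elsewhere. We use the Airy and hypergeometric systems
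$$\partial_\zeta\Phi_0=\tfrac32C\,\Phi_0\quad(\ell=3),\qquad\quad\zeta\partial_\zeta\Phi_0=\big(\theta_b+\tfrac1NC\big)\Phi_0\quad(\ell=1).$$
Since $\theta_b$ and $\Delta$ are traceless, the formal exponents at infinity vanish. After a constant gauge transformation, the sectorial solutions have the form
$$\Phi_0=R_0(\zeta)\,Y_0\,e^{\Xi^\ell}, \tag{3.1}$$
where $R_0$ has an asymptotic series $1+O(1/\zeta)$ in integer powers of $\zeta$.

These solutions jump on the rays where some $\xi_i^\ell-\xi_j^\ell$ is negative. The jumps are unipotent, with off-diagonal entries only in those positions $(i,j)$. The entries are nonzero constants for $\ell=3$, and polynomials in $e^{2\pi i\theta_b}$ for $\ell=1$ [DM]. Near $b$ we put $\zeta=c_b^{m/\ell}(z-b)$ and identify the columns of $Y_0$ with the branches of $\mathbb L$.

### 3.2. Networks

For a path $\mathsf c$ on $\Sigma$ from $z^j$ to $z^i$, $i\neq j$, let $T_{\mathsf c}$ be parallel transport in $\mathbb L$, regarded as an endomorphism of the fibre of $\pi_*\mathbb L$ at $z$.

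**Definition 3.1.** A *network* $\mathcal W$ on a regular curve is a finite graph in $\mathbb P^1$ whose cooriented edges carry labels $1+\sum k_{\mathsf c}T_{\mathsf c}$. The sums are finite, the $k_{\mathsf c}$ are independent of $\alpha,\beta$, and the following conditions hold.

1. Near each branch point, $\mathcal W$ consists of the rays and jumps of the local model.
2. Near each irregular pole it consists of radial segments. Each label has one off-diagonal entry, and the segment is close to a direction of fastest decay of the corresponding exponential.
3. Around every other vertex, the product of the labels is $1$ for all $\alpha,\beta$.
4. Away from the branch points, $\operatorname{Re}\int_{\mathsf c}\lambda<0$ for every path $\mathsf c$ in a label.

Regluing $\pi_*\mathbb L$ by the labels gives a local system $V$ on the complement of the poles of (1.1). It has monodromy $e^{2\pi i\theta_a}$ at Fuchsian poles, framed by the local model. At an irregular pole, multiply the labels in each of $2r_a$ sectors of opening $\pi/r_a$ whose sides avoid the directions of fastest decay. The products are triangular and serve as Stokes matrices.

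This defines framed monodromy data $M_{\mathcal W}(\alpha,\beta)$, with entries that are Laurent polynomials in $e^\alpha,e^\beta$. Up to isotopy, a network remains a network on all nearby curves and defines the same data there.

**Proposition 3.2.** *Every regular Boutroux curve carries a network.*

*Proof.* Let $X$ be the complement of small open discs around the poles and branch points. Consider the finite covering $\widetilde X=\{(z^i,z^j):z\in X,\ i\ne j\}$ and the harmonic function $h=u(z^j)-u(z^i)$ on it. Every path from $z^j$ to $z^i$ has $\operatorname{Re}\int\lambda=-h$.

Call $h$ the *level* of the entry $(i,j)$. The level of a label is the least level of its nonzero off-diagonal entries. Labels of positive level form a unipotent group, and the level of a commutator is at least the sum of the two levels.

The function $h$ is nowhere locally constant, so it has no interior local maximum. Near a branch point, $h=h(b)+\operatorname{Re}\big(cw^k(1+O(w))\big)$ with $w=(z-b)^{1/m}$ and $c\neq0$. At a local maximum along a small circle around $b$, the function therefore increases into $X$. So all local maxima of $h$ on $\widetilde X$ lie over the circles around irregular poles, and they are close to directions of fastest decay. Every component of a set $\{h>\mathrm{const}\}$ contains such a point.

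Start with the model rays, stopped at $\partial X$. Call a vertex a *defect* if the product of labels around it is not $1$. The initial defects have level at least $2h_0$ for some $h_0>0$.

Suppose that all labels in $X$ have level at least $h_0$, and all defects have level at least $h_1\ge2h_0$. Factor each defect into elementary matrices, which have level at least $h_1$. Cancel each factor by a new edge. Lead this edge along a generic path in $\{h>h_1-h_0/2\}$ to a point near a local maximum of $h$, and then radially to the pole.

The old defects disappear. The new ones are commutators at crossings in $X$, of level at least $h_1+h_0/2$. Since $h$ is bounded on $\widetilde X$, the procedure stops after finitely many rounds. $\square$

**Remark 3.3.** The proof also applies to a nodal Boutroux curve, if we remove small discs around the projections of the nodes as well. Any finite set of edges ending on the boundaries of these discs, with labels of positive level, can then be completed outside. The new labels are polynomials in the given entries and in parallel transports over $X$.

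## 4. Asymptotic analysis

Let $\mathcal W$ be a network on a regular curve, which need not be Boutroux. We solve the inverse monodromy problem with times $st$ and data $M_{\mathcal W}(\alpha,\beta)$, where
$$\alpha=s\oint_{\mathsf a}\lambda+\alpha^\circ,\qquad\beta=s\oint_{\mathsf b}\lambda+\beta^\circ .$$
We call $(t,\Sigma,\alpha^\circ,\beta^\circ)$ the *slow variables*. The differential $\Omega-s\lambda$ and the vector $U$ depend only on them. Until Proposition 4.2 they stay in a compact set on which $\vartheta(U)\ne0$.

Up to a constant left factor, $\Psi=Y(z)e^{S(z)}$, where $S=s\operatorname{diag}\int^{z^j}\lambda$ and $Y$ depends only on the slow variables. Estimates of 1-forms refer to the slow variables and $\ln s$. Everything is holomorphic in these variables, with $s$ in a small sector, so estimates may be differentiated.

### 4.1. Parametrices

Fix a small disc $D_b$ around a branch point. Put $c=sc_b$, $\zeta=c^{m/\ell}(z-b)$ and $\xi=\zeta^{1/m}$. On the ramified sheets write
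$$S=S_0+\Xi^\ell+\sigma(\Xi),\qquad\sigma(\xi)=O\big(s^{-1/\ell}\xi^{\ell+1}\big),$$
where $S_0$ is the average of $S$ over these sheets. On the other sheets put $S_0=S$. Then
$$\Psi=H(z)\,c^{-m\Delta/\ell}\,e^{S_0}\,(\Psi_0\oplus1),\qquad\Psi_0=e^{\sigma(C)}Y_0(\zeta)e^{\Xi^\ell}, \tag{4.1}$$
where $H$ is holomorphic and invertible in $D_b$ and depends only on the slow variables.

Let $R_*$ be a partial sum of the series of $R_0$, and let $\rho=s^{\epsilon_0}$. For $|\zeta|\asymp\rho$ we have
$$R_*e^{\sigma(C)}R_*^{-1}=1+O\big(s^{-1/\ell}\rho^{k}\big),$$
with $k$ depending only on $N$. Take $\epsilon_0>0$ small. This loop then factorizes on $|\zeta|=\rho$ as $X_-^{-1}X_+$, where $X_+=1+O(s^{-\varepsilon})$ inside and $X_-=1+O(s^{-\varepsilon}/\zeta)$ outside. Define
$$P_0=X_+\Phi_0\quad(|\zeta|<\rho),\qquad\quad P_0=J_0\Psi_0,\quad J_0=X_-R_*\quad(|\zeta|>\rho).$$
Let $P$ be given by (4.1) with $P_0$ in place of $\Psi_0$.

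Call a quantity *negligible* if it can be made smaller than any given power of $s$ by taking enough terms in $R_*$. For $|\zeta|<\rho$, the matrix $P$ has exactly the required jumps and singularity. Its jump on $|\zeta|=\rho$ is negligible by (3.1). So is $\det J_0-1$, since $\operatorname{Tr}\sigma(C)=0$.

On $\partial D_b$ we have $J_0-1=O(s^{-m/\ell})$, and conjugation by $c^{m\Delta/\ell}$ costs at most $s^{(m-1)/\ell}$. Hence
$$J:=P\Psi^{-1}=1+O(s^{-1/3})\quad\text{on }\partial D_b .$$

We look for $\Phi$ in the form $RP$ inside the discs and $R\Psi$ outside. By conditions 2 and 4 of Definition 3.1, the jumps of $R$ on the remaining edges are negligible and vanish to infinite order at the irregular poles. The small norm theorem [FIKN, Chapter 8] gives a solution with $R=1+O(s^{-1/3})$. Thus $\Phi$ solves the inverse monodromy problem.

### 4.2. Asymptotics of $\omega$

Since $A$ is of order $s$, the estimate for $R$ cannot simply be inserted in (1.2). We treat the large terms exactly.

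**Lemma 4.1.** *The form $\hat\omega=\omega+\frac1{2\pi i}\alpha\cdot d\beta$ satisfies*
$$\hat\omega=d\ln\big(\mathcal N(st,s\Sigma;\alpha)\,\vartheta(U)\big)+O(s^{-\varepsilon}).$$

*Proof.* Write $A_P=P'P^{-1}$, let $\omega_b[P]$ be the residue at $b$ in (1.2) computed for $P$, and put $\langle f\rangle=\frac1{2\pi i}\oint_{\partial D_b}\operatorname{Tr}f\,dz$. Cauchy's theorem will be applied face by face, and the negligible contributions of the edges are omitted. For $W$ holomorphic and invertible at $b$,
$$\omega_b[WP]=\omega_b[P]+\operatorname{res}_b\operatorname{Tr}(A_PW^{-1}\delta W). \tag{4.2}$$
The same formula holds at irregular poles.

*Step 1: localization.* Let $R_+$ and $R_-=R_+J$ be the inner and outer values of $R$ on $\partial D_b$. Apply (4.2) at the irregular poles and move the contour to the circles. This gives
$$\omega=\sum_{r_a>0}\omega_a[\Psi]+\sum_b\Big(\omega_b[P]+\langle A_PR_+^{-1}\delta R_+\rangle-\langle A_\Psi R_-^{-1}\delta R_-\rangle\Big).$$
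Since $A_P=J'J^{-1}+JA_\Psi J^{-1}$,
$$\langle A_\Psi R_-^{-1}\delta R_-\rangle=\langle A_PR_+^{-1}\delta R_+\rangle-\langle J'J^{-1}R_+^{-1}\delta R_+\rangle+\langle A_\Psi J^{-1}\delta J\rangle .$$
The middle term is $O(s^{-2/3})$. Therefore
$$\omega=\omega[\Psi]+\sum_b\varpi(P,\Psi)+O(s^{-2/3}),\qquad\varpi(P,\Psi):=\omega_b[P]-\omega_b[\Psi]-\langle A_\Psi J^{-1}\delta J\rangle .$$

*Step 2: removal of the prefactors.* For $W$ holomorphic and invertible in $D_b$, put $\eta=W^{-1}\delta W$. The same two identities give
$$\varpi(WP,W\Psi)-\varpi(P,\Psi)=\big\langle J'J^{-1}\eta-W^{-1}W'\,(J^{-1}\delta J+J^{-1}\eta J-\eta)\big\rangle .$$
Apply this to the three factors in (4.1), starting from the pair $(P_0,\Psi_0)$.

- The factor $e^{S_0}$ commutes with $J_0$. Its contribution involves only $\ln\det J_0$ and is negligible.
- The factor $c^{-m\Delta/\ell}$ is constant in $z$, and $J_0'J_0^{-1}=O(\zeta^{-2})$ at infinity. It contributes zero.
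- The factor $H$ is bounded and contributes $O(s^{-1/3})$.

*Step 3: the local term.* It remains to find $\varpi(P_0,\Psi_0)$. Put $\theta_b=0$ if $b$ is not a pole. A variation at fixed $z$ is the variation at fixed $\zeta$ plus $\chi\,\partial_\zeta$, where
$$\chi=\tfrac m\ell\,\zeta\,\delta\ln c-c^{m/\ell}\delta b .$$
At fixed $\zeta$ only $\sigma$ and $X_\pm$ vary. Moving the contour to $|\zeta|=2\rho$ shows that their contribution is $O(s^{-\varepsilon})$.

For the second part, let primes denote $\partial_\zeta$. For a solution $G(\zeta)\zeta^T$ with coefficient matrix $A$, and for $J_0$, we have
$$\begin{aligned}2\operatorname{Tr}(AG'G^{-1})&=\operatorname{Tr}A^2+\operatorname{Tr}(G'G^{-1})^2-\zeta^{-2}\operatorname{Tr}T^2,\\
2\operatorname{Tr}(A_{\Psi_0}J_0^{-1}J_0')&=\operatorname{Tr}A_{P_0}^2-\operatorname{Tr}A_{\Psi_0}^2-\operatorname{Tr}(J_0^{-1}J_0')^2 .\end{aligned}$$
In $\varpi$ the terms $\operatorname{Tr}A^2$ cancel. The term $\chi\operatorname{Tr}(J_0^{-1}J_0')^2$ is $O(\zeta^{-3})$ and integrates to zero. What remains is $-\frac m{2\ell}(\operatorname{Tr}\theta_b^2-\operatorname{Tr}\Delta^2)\,\delta\ln c$.

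Finally, the framings refer to $(z-b)^T$ rather than $\zeta^T$. By property 3, this adds $\frac m\ell(\operatorname{Tr}\theta_b^2-\operatorname{Tr}\Delta^2)\,\delta\ln c$. In total,
$$\varpi(P,\Psi)=\tfrac m{2\ell}\big(\operatorname{Tr}\theta_b^2-\operatorname{Tr}\Delta^2\big)\,\delta\ln c+O(s^{-\varepsilon})=\kappa_b\,\delta\ln(sc_b)+O(s^{-\varepsilon}).$$
Proposition 2.1 finishes the proof. $\square$

### 4.3. Normalized tau function

**Proposition 4.2.** *If $\Sigma$ is Boutroux, then $\hat\omega$ is closed. Whenever $\hat\omega$ is closed, there is a unique holomorphic function $\tau_{\mathcal W}$ on $\mathcal T\times\mathbb C^{2g}$ with $d\ln\tau_{\mathcal W}=\hat\omega$ and*
$$\tau_{\mathcal W}(st;\alpha,\beta)=\mathcal N(st,s\Sigma;\alpha)\big[\vartheta(U)+O(s^{-\varepsilon})\big], \tag{4.3}$$
*locally uniformly in the slow variables, including near $\vartheta(U)=0$. The same function serves along any connected family of curves over which $\mathcal W$ varies continuously. For $n,n'\in\mathbb Z^g$,*
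$$\tau_{\mathcal W}(t;\alpha+2\pi in,\beta+2\pi in')=e^{n\cdot\beta}\,\tau_{\mathcal W}(t;\alpha,\beta). \tag{4.4}$$

*Proof.* By property 1, $d\hat\omega$ is a 2-form in $(\alpha,\beta)$ alone, and it is $2\pi i$-periodic. On a Boutroux curve all periods of $\lambda$ are imaginary. So there are $s_k\to\infty$ along which all periods of $s_k\lambda$ tend to zero modulo $2\pi i$. Lemma 4.1 then shows that $d\hat\omega$ vanishes on an open set, hence everywhere.

By property 2, a closed $\hat\omega$ is the logarithmic differential of a holomorphic function $\tau_{\mathcal W}$. The error in Lemma 4.1 is integrable in $\ln s$, and the set $\{\vartheta(U)\neq0\}$ is connected. So $\tau_{\mathcal W}/(\mathcal N\vartheta)$ tends to a single nonzero constant at the rate $s^{-\varepsilon}$. We normalize this constant to $1$. The maximum principle in $\beta^\circ$ extends (4.3) across the theta divisor.

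The two sides of (4.4) have the same logarithmic differential, so their ratio is constant. By (2.2),
$$e^{\mathcal F(\alpha)}\vartheta(U)=\sum_{n\in\mathbb Z^g}e^{\mathcal F(\alpha+2\pi in)-n\cdot\beta},$$
and this function satisfies (4.4). By (4.3) the constant is $1$. $\square$

### 4.4. Proof of Theorem A

Take a network from Proposition 3.2 and put $M=M_{\mathcal W}$. A tau function with these data equals $\mathcal C\tau_{\mathcal W}(\,\cdot\,;\alpha,\beta)$. For fixed $\alpha,\beta$, choose $n,n'$ depending on $s$ so that the shifted slow variables are bounded. Then $n+(\operatorname{Im}\mathbb B)^{-1}\operatorname{Im}U$ is bounded, and so
$$\operatorname{Re}\big(\mathcal F(\alpha+2\pi in)-\mathcal F(\alpha)-n\cdot\beta\big)=\pi\operatorname{Im}U\cdot(\operatorname{Im}\mathbb B)^{-1}\operatorname{Im}U+O(1).$$
Now (4.3) and (4.4) give (1.4).

*Density.* By Subsection 4.1, $A/s$ is close to $\Lambda=Y\operatorname{diag}(\lambda/dz)Y^{-1}$. As $\Sigma$ is irreducible, $\Lambda$ has no constant invariant subspace. Hence, for large $s$, only scalars commute with $A$. Near such a system, the systems with given times and exponents form, modulo conjugation, a manifold of dimension $2g$.

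By property 3, $d\omega$ descends to this manifold. Its pullback is the nondegenerate form $-\frac1{2\pi i}d\alpha\wedge d\beta$. So $M_{\mathcal W}$ is a local isomorphism there, and as the exponents vary its image contains an open set.

The map is algebraic in $e^\alpha,e^\beta,e^{2\pi i\theta}$. The variety of all monodromy data is irreducible, because Gauss decomposition solves the monodromy relation for two Stokes matrices and the formal monodromy at $\infty$. The image therefore contains a Zariski open dense set.

*Independence of the network.* Let $\mathcal W,\mathcal W'$ be two networks on $\Sigma$. By density, for generic exponents a generic $(\alpha,\beta)$ gives the same unframed data as some generic $(\alpha',\beta')$. Along the sequence $s_k$ used above, the two solutions are related by $\Phi'=C_k\Phi D_k$ with constant matrices $C_k,D_k$. In this paragraph primes refer to $\mathcal W'$.

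Normalize $\|C_k\|=1$ and pass to a limit $C_\infty$. It intertwines $\Lambda$ and $\Lambda'$, so it is invertible and $Y^{-1}C_\infty^{-1}Y'$ is diagonal. On a disc avoiding both networks, this matrix is the limit of $e^SD_ke^{-S}$, whose diagonal entries are constants. Thus the columns of $Y$ and $Y'$ have the same monodromy, and $(\alpha',\beta')\equiv(\alpha,\beta)$ modulo $2\pi i$.

By continuity, the two networks give the same $\omega_{\rm JMU}$ for all $\alpha,\beta$ and all exponents. So $\tau_{\mathcal W}/\tau_{\mathcal W'}$ is independent of $t$. By (4.3) and (4.4) it equals $1$. Covering a path of regular Boutroux curves by finitely many networks completes the proof. $\square$

## 5. Connection coefficient

### 5.1. Networks near a nodal curve

At fixed $t$, the variations of $\lambda$ on $\Sigma_0$ are the sections of its dualizing sheaf. Their residues at the nodes are subject only to the residue theorem on each component, and the $Z_e$ obey the same linear relations. So a maximal independent subset of the $Z_e$ is part of a coordinate system near $\Sigma_0$. A nearby curve is regular exactly when all $Z_e\ne0$.

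Consider a small disc around the projection of a node. Number the two sheets so that $\gamma$ is the counterclockwise loop on sheet 1. In a suitable coordinate $\zeta$, the two branches of $\lambda$ are their average plus
$$\mp\sqrt{\zeta^2-\mu}\;d\zeta,\qquad\text{or}\qquad\mp\sqrt{1-\mu/\zeta}\;d\zeta\quad\text{over a Fuchsian pole}.$$
The upper sign refers to sheet 1. The first is the standard normal form [Kos], and the second is its quotient by $\zeta\mapsto-\zeta$. In both cases $Z=\pi i\mu$.

Prolong the model rays along the trajectories on which $\lambda_1-\lambda_2$ is real. They approach the real and imaginary half-axes in the first case, and the two real half-axes in the second. Merge the lines approaching each half-axis into a single *exit* on the boundary of the disc. Call an exit *odd* if sheet 1 is recessive there and *even* otherwise.

If $\operatorname{Im}Z>0$, each odd exit receives one line. Each even exit receives two, or three in the Fuchsian case. If $\operatorname{Im}Z<0$, the roles are exchanged. Call these two pictures $+$ and $-$. If $Z\neq0$ is real, a saddle connection joins the two branch points, and a small rotation of the trajectories in either sense produces either picture. So picture $\pm$ satisfies condition 4 of Definition 3.1 whenever $\pm\operatorname{Im}Z\ge0$ and $Z\ne0$.

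By Remark 3.3, the exits can be completed once and for all on $\Sigma_0$. Condition 4 persists on nearby curves, because $u$ is continuous at the nodes. Thus every choice of signs gives a network on the nearby regular curves whose $Z_e$ lie in the corresponding closed half-planes.

**Lemma 5.1.** *Let $Z<0$, and let $X$ be the monodromy of $\mathbb L$ along $\gamma$. Put $f=1-X$, or $f=(1-Xe^{2\pi i\theta})(1-Xe^{-2\pi i\theta})$ over a Fuchsian pole. Let $\mathbb L^-$ be obtained from $\mathbb L$ by multiplying transport along each path $\mathsf c$ by $f^{\gamma\circ\mathsf c}$. Then picture $+$ with $\mathbb L$ and picture $-$ with $\mathbb L^-$ have the same labels at the exits. Over a Fuchsian pole, the change of framing at that pole adds to $\omega$ the form*
$$\theta\,d\ln\frac{1-Xe^{2\pi i\theta}}{1-Xe^{-2\pi i\theta}} .$$

*Proof.* Each exit receives exactly one line that does not follow the saddle connection. It is common to both pictures. Its entry $T_k$ is a nonzero constant times a parallel transport. Each further line follows the saddle connection once or twice, so its entry is a constant times $XT_k$ or $X^2T_k$. A multiple exit therefore has entry $\tilde f(X)T_k$, where $\tilde f(0)=1$ and $\deg\tilde f\le\deg f$.

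Around the boundary of the disc, the monodromy of $V$ is the product of the exit labels and $\operatorname{diag}(X,X^{-1})$. In the first case it is the identity. A diagonal entry of this relation shows that the product of two consecutive exit entries is a monomial multiple of $1-X$. In the Fuchsian case its trace is $2\cos2\pi\theta$, and the product of the two entries is a monomial multiple of $1-2X\cos2\pi\theta+X^2$. In both cases $\tilde f=f$.

The entries are thus $(T_{\rm odd},fT_{\rm even})$ in picture $+$ and $(fT_{\rm odd},T_{\rm even})$ in picture $-$. The path of $T_{\rm odd}$ leaves the disc on sheet 1, so $\gamma\circ\mathsf c=-1$ for it, while $\gamma\circ\mathsf c=1$ for $T_{\rm even}$. This proves the first assertion.

In the Fuchsian case, let $\phi_1,\phi_2$ be flat sections of $V$ spanning the two sheets on the upper boundary arc. Write $\phi_j=A_jv_++B_jv_-$, where $v_\pm$ are eigenvectors of the monodromy $\mathsf M$ with eigenvalues $e^{\pm2\pi i\theta}$. Up to a scalar, the framing of the model is fixed by the section that is recessive along its ray. This section is $\phi_2$ in picture $+$ and $\phi_1$ in picture $-$. By property 3, $\omega$ changes by $\theta\,d\ln(A_1B_2/A_2B_1)$.

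Going counterclockwise, the even exit preserves $\phi_2$ and the odd exit adds a multiple of $\phi_1$ to it. So $\det(\phi_1,\mathsf M\phi_2)=X^{-1}\det(\phi_1,\phi_2)$. This is equivalent to
$$\frac{A_1B_2}{A_2B_1}=\frac{1-Xe^{2\pi i\theta}}{1-Xe^{-2\pi i\theta}}. \qquad\square$$

### 5.2. Proof of Theorem B

Let $\mathcal W^\pm$ be the networks with the signs of $\Sigma_\pm$. Let $\Sigma_*$ be a nearby curve on which each $Z_e$ equals $i$ times its value on $\Sigma_+$, and so is negative. Join $\Sigma_+$ to $\Sigma_*$, and $\Sigma_*$ to $\Sigma_-$, by straight segments in the coordinates of Subsection 5.1. This is a path of the kind prescribed in the theorem. The network $\mathcal W^+$ is valid on the first segment and $\mathcal W^-$ on the second.

The spin structure of $\vartheta$ has the quadratic form $m\cdot n$ modulo 2 [Joh], while $\sqrt{dz}$ induces the bounding spin structure on $\gamma_e$. Hence the monodromy of $\mathbb L$ along $\gamma_e$ is $X_e=e^{2\pi i\nu_e}$, and the factor $f$ of Lemma 5.1 is $e^{L_e}$.

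Since $\gamma_e\circ\mathsf a=-n_e$ and $\gamma_e\circ\mathsf b=m_e$, the lemma shows that the two networks give the same unframed data under (1.5). The framing at $p\in\mathcal P$ is multiplied by $\prod_{e\in F}e^{(\gamma_e\circ l_p)L_e}$. At Fuchsian poles that are not under a node in $F$, it changes only by a scalar. By property 3 and Lemma 5.1,
$$\hat\omega^--\hat\omega^+=\frac{\alpha^-\cdot d\beta^--\alpha^+\cdot d\beta^+}{2\pi i}+\sum_{e\in F}\Big[\sum_p(\gamma_e\circ l_p)\theta_p\,dL_e+\sum_{\nu\in I_e}(\nu-\nu_e)\,d\ln(1-e^{2\pi i\nu})\Big].$$
The vanishing cycles are disjoint, so $n_e\cdot m_{e'}$ is symmetric in $e,e'$. Therefore
$$\alpha^-\cdot d\beta^--\alpha^+\cdot d\beta^+=\tfrac12\,d\big[(\alpha^--\alpha^+)\cdot(\beta^++\beta^-)\big]+\sum_{e\in F}(m_e\cdot\alpha^++n_e\cdot\beta^+)\,dL_e .$$
For $\operatorname{Im}\nu>0$ we have the identity
$$\ln\mathsf E(\nu)=\nu\ln(1-e^{2\pi i\nu})+\frac1{2\pi i}\operatorname{Li}_2(e^{2\pi i\nu}). \tag{5.1}$$
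Indeed, both sides have differential $\nu\,d\ln(1-e^{2\pi i\nu})$ and tend to $-i\pi/12$ as $\nu\to0$.

It follows that $\hat\omega^--\hat\omega^+=d\ln\Upsilon$, where $\Upsilon$ is the right side of (1.6). In particular $\hat\omega^-$ is closed, and
$$\tau_{\mathcal W^-}(t;\alpha^-,\beta^-)=\Upsilon_0\,\Upsilon\,\tau_{\mathcal W^+}(t;\alpha^+,\beta^+) \tag{5.2}$$
for a constant $\Upsilon_0$.

To find $\Upsilon_0$, let $s\to\infty$ on $\Sigma_*$ with the slow variables fixed and $\vartheta(U)\neq0$. Both networks are valid there, and each $X_e$ is exponentially small. With principal branches, so are $L_e$, the shifts (1.5) and, by (5.1), $\ln\Upsilon$. By (4.3), both tau functions in (5.2) are asymptotic to the same expression $\mathcal N\vartheta(U)$. Hence $\Upsilon_0=1$.

By analytic continuation and (4.4), the identity holds for all branches of the $L_e$. Since $\tau=\mathcal C_\pm\tau_{\mathcal W^\pm}$, formula (1.6) follows. $\square$

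The proof did not use that $\Sigma_-$ is Boutroux. So (4.3) and (5.2) hold for the signs of *every* regular curve near $\Sigma_0$.

### 5.3. Proof of Theorem C

By (4.4), there is a convergent Fourier expansion
$$\tau_{\mathcal W^+}(st_0;\alpha,\beta)=\sum_{n\in\mathbb Z^g}e^{-n\cdot\beta}\mathcal Z(\alpha+2\pi in),$$
where $\mathcal Z$ is entire. As all $n_e=0$, formula (5.2) shows that changing the signs at a set $F$ of nodes multiplies $\mathcal Z$ by $\prod_{e\in F}\prod_{\nu\in I_e}\mathsf E(\nu)$. Changing all signs gives another entire function. By our assumption on the differences of the $\nu$, the poles of one factor $\mathsf E$ cannot be cancelled by zeros of another. So $\mathcal Z$ is divisible by $\prod_\nu G(1+\nu)$.

Next we check the singularities of (1.7). Let $b_1,b_2$ be the merging branch points. The degeneration formulae of [Fay, Chapter 3] and [KKZ] give $\tau_B^{-1/2}\asymp(b_1-b_2)^{-1/8}$ and the behaviour of $\mathcal F$. The $c_b$ are read off from the normal forms. Up to holomorphic nonvanishing factors:

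| node | $b_1-b_2$ | $e^{\mathcal F}$ | $\tau_B^{-1/2}$ | $\prod c_b^{\kappa_b}$ |
|---|---|---|---|---|
| ordinary | $Z_e^{1/2}$ | $Z_e^{\nu_e^2/2}$ | $Z_e^{-1/16}$ | $Z_e^{-1/48}$ |
| over a pole | $Z_e$ | $Z_e^{\nu_e^2}$ | $Z_e^{-1/8}$ | $Z_e^{\theta^2-1/24}$ |

These powers cancel the powers of $y_e=sZ_e/2\pi i$ in (1.7). So $\mathcal Z/\mathcal N_0$ is holomorphic in $\alpha/s$ in a fixed ball around $\alpha_0$.

Let $\Sigma_\alpha$ range over a compact set of regular curves in this ball. The average of $\vartheta(U)$ over $\operatorname{Im}\beta$ is $1$. Averaging (4.3) for the appropriate signs therefore gives
$$\mathcal Z\prod_{e\in F}\prod_{\nu\in I_e}\mathsf E(\nu)=\mathcal N\,\big(1+O(s^{-\varepsilon})\big).$$
Put $\mathsf G(\nu)=e^{-\zeta'(-1)}(2\pi)^{-\nu/2}G(1+\nu)$. For bounded $\nu-y$ and $|\arg y|\le\pi/2$, the Barnes expansion reads
$$\mathsf G(\nu)=y^{\frac{\nu^2}2-\frac1{12}}\,e^{\frac{y^2}4-\nu y}\big(1+O(1/y)\big).$$
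The function $\mathsf E(\nu)\mathsf G(\nu)=e^{i\pi\nu^2/2-i\pi/12}\,\mathsf G(-\nu)$ has the same expansion for $\pi/2\le\arg y\le3\pi/2$. Hence $\mathcal Z/\mathcal N_0=1+O(s^{-\varepsilon})$ on compact sets avoiding the hyperplanes $Z_e=0$. By the maximum principle on discs transversal to these hyperplanes, the estimate holds throughout a smaller ball.

It remains to bound the other terms of the series. For curves over $t_0$ with $\oint_{\mathsf a}\lambda=2\pi ix$, $x\in\mathbb R^g$, let $\varphi(x)$ be $\operatorname{Re}\mathcal F$ computed with $\Omega=\lambda$ and zero exponents. By (2.2), $\nabla\varphi=\operatorname{Re}\oint_{\mathsf b}\lambda$, and the Hessian is $-2\pi\operatorname{Im}\mathbb B$. So $\varphi$ is $C^1$ and strictly concave. Since $\Sigma_0$ is Boutroux, its maximum is at $x_0=\alpha_0/2\pi i$.

For a regular point $x_k$, apply (4.3) and (5.2) with $\operatorname{Re}\beta=s\nabla\varphi(x_k)$. The factors $\mathsf E$ and their inverses are $e^{O(s)}$ there, because no $\nu$ is an integer. Cauchy's estimate for Fourier coefficients gives, for all $n$,
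$$\ln|\mathcal Z(\alpha+2\pi in)|\le s^2\big[\varphi(x_k)+\nabla\varphi(x_k)\cdot(n/s-x_k)\big]+O(s).$$
Let the $x_k$ form a fine finite net on the sphere $2\pi|x-x_0|=\delta$. Outside this sphere, the least of the brackets is at most $\varphi(x_0)-c|n/s-x_0|$ with $c>0$.

The omitted terms therefore add up to $O(e^{s^2(\varphi(x_0)-c')})$ with $c'>0$. A term with $n-sx_0$ bounded has modulus $e^{s^2\varphi(x_0)+O(s)}$, so its error absorbs them. $\square$

## 6. Boutroux curves

### 6.1. Proof of Theorem D(a)

For $N=2$ a spectral curve is a quadratic differential $q=\lambda^2$ in an affine space over $H^0(K^2(D))$. Call the zeros of $q$ as a section of $K(D)^2$ its *critical points*. They include the Fuchsian poles, and their multiplicities add up to $2g+2$. The curve is regular if all multiplicities are 1, and nodal if all are at most 2. It is Boutroux exactly when, on its normalization $\widetilde\Sigma$, we have $\operatorname{Re}\lambda=du$ with $u$ odd and zero over the critical points.

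*Existence and uniqueness.* Fix $q_0$ in the affine space. Let $X_\rho$ be the complement of the discs $|x_a|<\rho$ around the irregular poles, and put
$$\mathcal E(q)=\lim_{\rho\to0}\int_{X_\rho}\big(|q|-|q_0|\big)+\pi\operatorname{Re}\sum_p\operatorname{res}_pQ_p\lambda .$$
Near a pole, $\lambda=dQ_p+f\,dx_a$ with $f$ holomorphic. The cross term in $|q|$ integrates to zero on circles, so the limit exists. The residues are affine in $q$. Thus $\mathcal E$ is convex. It is strictly convex, since $|q_1+q_2|\equiv|q_1|+|q_2|$ forces $q_1=q_2$.

Bound the integral over the discs from below by its tangent at $q_0$. This shows that the slope of $\mathcal E(q_0+R\phi)$ as $R\to+\infty$ is at least
$$\int_{X_\rho}|\phi|+\mathcal L(\phi)-O(\rho^2),$$
where $\mathcal L$ is the linear part of the residue term. If $\phi$ is integrable, then $\mathcal L(\phi)=0$. Otherwise the integral tends to infinity as $\rho\to0$. So the slope is positive for every $\phi\neq0$. Hence $\mathcal E$ has a unique minimum, and it depends continuously on $t$.

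Write $\operatorname{Re}\lambda=d(\chi\operatorname{Re}Q)+\sigma$, where $\chi$ is a cutoff near $\mathcal P$ and $\sigma$ is a smooth closed real form on $\widetilde\Sigma$. With $\eta=\phi/2\lambda$, the derivative of the area term in the direction $\phi$ is $\operatorname{Re}\,i\int\eta\wedge\operatorname{Re}\lambda$. By Stokes' theorem, the exact part cancels the derivative of the residue term. So $q$ is the minimum exactly when
$$\int_{\widetilde\Sigma}\eta\wedge\sigma=0\quad\text{for all }\phi. \tag{6.1}$$

The forms $\eta$ include all holomorphic differentials, so (6.1) makes $\sigma$ exact. They also include all odd differentials with simple poles over the critical points of even multiplicity. This allows $u$ to be normalized to vanish there. At the other critical points $u$ vanishes because it is odd. Conversely, if $u$ vanishes over all critical points, Stokes' theorem gives (6.1). Hence the minimum is the unique Boutroux curve.

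*Dimension count.* Consider a stratum of differentials with $k$ critical points of given multiplicities and $n$ irregular poles. Modulo affine changes of $z$ it has complex dimension $k+n-2$. The absolute and relative periods of $\lambda$ are local coordinates on it [BCGGM].

Put $\epsilon=1$ if $q$ is a square and $\epsilon=0$ otherwise. The vanishing of the residues imposes $n-\epsilon$ independent linear conditions. The Boutroux condition makes the remaining coordinates imaginary. So the Boutroux curves in the stratum form a family of real dimension $k-2+\epsilon$. Modulo affine changes, $\mathcal T$ has real dimension $2g$. The corresponding times thus have codimension at least $2g+2-k-\epsilon$.

If the curve is not regular, then either $\epsilon=0$ and $k\le2g+1$, or $\epsilon=1$ and $k\le g+1$. If it is not nodal, these bounds improve to $2g$ and $g$. The codimensions are at least 1 and 2 respectively.

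*Connection constants.* Join two regular directions by a generic path, which meets only nodal curves. Cover it by finitely many neighbourhoods in which Theorem B applies, and choose regular points in the overlaps. The connection constant is the product of the resulting factors (1.6). $\square$

### 6.2. Proof of Theorem D(b)

Choose the entries $Q_j$ of $Q_\infty$ with imaginary coefficients, so that all roots of all the differences $Q_i'-Q_j'$ are real, simple and distinct. For instance, perturb distinct imaginary multiples of one real polynomial whose derivative has simple real roots. The union $\Sigma_0$ of the graphs $\lambda=dQ_j$ is then a nodal Boutroux curve, with $u=\operatorname{Re}Q_j$. Its dual graph $\Gamma$ has $N$ vertices and $r_\infty-1$ edges between any two of them. Since $g\ge1$, all degrees are at least 2.

On nearby curves write $Z_e=2\pi iy_e$, where $y$ is a cycle on $\Gamma$. The curve is Boutroux when $y$ is real and the periods along the cycles of $\Gamma$ are imaginary. By the Picard–Lefschetz formula, the latter condition reads
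$$\Pi\big(y_e\ln|y_e|+\varphi_e(t)\big)+O(|y|)=0 .$$
Here $\Pi$ is the orthogonal projection onto cycles, and $\varphi_e=\pm\operatorname{Re}(Q_i-Q_j)(z_e)$ at the node $z_e$ of the union of graphs over $t$.

Put $t=t_0+\epsilon\dot t$ and $y=\epsilon\eta/\ln(1/\epsilon)$. The equation becomes $\eta=\Pi\dot\varphi+o(1)$. If all components of $\Pi\dot\varphi$ are nonzero, Brouwer's theorem gives a solution with all $y_e\neq0$, that is, a regular Boutroux curve.

It remains to check that no component of $\Pi\dot\varphi$ vanishes for all $\dot t$. Let $e$ join $i$ to $j$, and let $I$ be the unit electrical current from $i$ to $j$. Then $(\Pi\dot\varphi)_e=\dot\varphi_e-\sum_{e'}I_{e'}\dot\varphi_{e'}$. Vary $Q_i$ by $(z-z_e)^2$, subtracting the trace and the constant term, which do not affect $\Pi\dot\varphi$. The component becomes $\mp\sum_{e'\ni i}I_{e'}(z_{e'}-z_e)^2$. It is nonzero, because the current leaves $i$ along every edge. $\square$

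### 6.3. A check: Painlevé II

Take $N=2$, $Q_\infty=(z^3/3+tz/2)\operatorname{diag}(1,-1)$ and $\theta_\infty=0$, where $t$ is now the Painlevé variable. Then $\lambda^2=\big((z^2+t/2)^2+h\big)dz^2$, and
$$\tau_B^{-1/2}\prod_bc_b^{-1/24}=\mathrm{const}\cdot\Big(\oint_{\mathsf a}\frac{dz^2}{\lambda}\Big)^{-1/2}\big(h^2(t^2+4h)\big)^{-1/12}.$$
The two kinds of canonical rays correspond to $h=0$, with two nodes, and $h=-t^2/4$, with one.

In each case take the vanishing cycle as $\mathsf a$. By the modular transformation of $\vartheta$, this change of marking preserves the modulus of the constant. Up to a common factor, the modulus of the expression above behaves as $2^{-1/2}y^{-1/6}$ in the first case and as $2^{-5/12}|t|^{-1/8}y^{-1/12}$ in the second.

Each node contributes $e^{-\zeta'(-1)}$ to (1.7). So the numerical factor in the connection constant has modulus $2^{1/12}e^{\zeta'(-1)}$. In the normalization of [ILTZ], where $|t|^{-1/8}$ is replaced by $(8|t|^{3/2})^{-1/12}$, this becomes $2^{1/3}e^{\zeta'(-1)}$. In that of [ILP], where $t$ is rescaled by $2^{1/3}$, it becomes $2^{1/24}e^{\zeta'(-1)}$. Both values agree with those papers, where they were obtained from Hastings–McLeod solutions.
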